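# Sums of three cubes with prime denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a$ be a nonzero integer not congruent to $\pm4$ modulo $9$. For infinitely many primes $p$, the equation $x^3+y^3+z^3=a$ has a rational solution with denominator $p$. On the complement of a smooth hyperplane section in any smooth cubic surface over $\mathbf Q$ with a rational point, strong approximation holds away from a fixed finite set of places and one variable prime.

## 1. Introduction

Cubes are congruent to $0$ or $\pm1$ modulo $9$, so the equation
$$x^3+y^3+z^3=a \tag{1.1}$$
has no integer solution when $a\equiv\pm4 \pmod 9$. Heath-Brown [HB92] conjectured that it has infinitely many for every other $a$. Even the existence of one solution is open, for instance when $a=114$ (see [BS21], [Gre26]). Over $\mathbf Q$ the equation is always soluble, by an identity going back to Ryley [Ryl25], but this identity does not detect the condition modulo $9$.

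Colliot-Thélène and Wittenberg [CTW12] proved that the integral Brauer–Manin obstruction excludes no further value of $a$. They asked whether this obstruction governs the integral points on the complement of a smooth hyperplane section in a smooth cubic surface. Their computations have since been extended to all diagonal equations [LMU23]. The known general existence theorems for (1.1) are statistical. Wooley [Woo15] shows that $\gg N^{0.917}$ integers up to $N$ are sums of three cubes. Wang [Wan21] obtains almost all admissible integers under conjectures on Hasse–Weil $L$-functions and on square-free values.

The purpose of this article is to prove an unconditional statement for each individual $a$:

> *A nonzero integer $a$ satisfies $a\not\equiv\pm4\pmod 9$ if and only if there are infinitely many primes $p$ for which $x^3+y^3+z^3=ap^3$ has a solution in integers not all divisible by $p$.*

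This is Theorem 4.1. Thus the integral Hasse principle for sums of three cubes holds after inverting a single prime, which can be chosen outside any given finite set. We do not prove the conjecture itself, which asks for denominator $1$.

Theorem 4.1 comes from an approximation theorem valid for all the surfaces in the question of [CTW12] over $\mathbf Q$ that have a rational point (Theorem 4.2). We also observe that the density statement proposed in [CTW12, Question 5.8 (ii)] is false as it stands (Example 5.2).

The method is as follows. The tangent plane at a general rational point $P$ cuts out a rational curve, along which the denominator is essentially a binary cubic form. Heath-Brown and Moroz [HBM04], following [HB01], proved that such forms represent primes. The difficulty lies in the fixed factors of the denominator: the curve must have an $\ell$-adic integral point for *every* prime $\ell$, including those dividing the denominator of $P$. For large $\ell$ we show that this fails only in codimension $2$. For the other primes we need a rational point that is already integral there. At $\ell=3$ Ryley's curve does not suffice, and we construct a second rational curve by means of a $3$-isogeny.

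The chord and tangent constructions are those of Segre and Manin [Man86]. Their use for weak approximation is due to Swinnerton-Dyer [SD01], on whose work Proposition 2.2 is modelled. See [AP26] for their use in avoiding subsets of codimension $2$. The theorem of Heath-Brown and Moroz has been applied to rational points before, notably in [HW16]. For denominators, the closest earlier result is that of Sofos and Wang [SW19]. It provides points whose coordinates have a bounded number of prime factors, with a bound depending on the variety.

Section 2 contains the algebra and the geometry. Section 3 produces the point $P$, and Section 4 the prime denominators. Section 5 gathers some complements.

*Notation.* Throughout, $F\in\mathbf Z[x,y,z]$ is a polynomial of degree $3$, with cubic part $f$ and homogenisation $G(x,y,z,t)$. We let $X\subset\mathbf P^3_{\mathbf Q}$ be the surface $G=0$, we let $D\subset X$ be the curve $t=0$, and we put $U=X\setminus D$. **Both $X$ and $D$ are assumed smooth.** The letters $\ell$ and $p$ denote primes, and $\mathcal U(\mathbf Z_\ell)$ is the set of zeros of $F$ in $\mathbf Z_\ell^3$. Irreducible varieties are nonempty.

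The tangent plane to $X$ at $P$ is $T_P$. For $P\in U$ we write
$$F(P+w)=dF_P(w)+q_P(w)+f(w),$$
where $q_P$ is a quadratic form. If $dF_P(w)=0$ and $f(w)\ne0$, the line through $P$ with direction $w$ cuts out the cycle $2P+R(P,w)$ on $X$, where
$$R(P,w)=P-\frac{q_P(w)}{f(w)}\,w. \tag{1.2}$$

## 2. Over a field of characteristic zero

In this section we extend scalars to an arbitrary field $k$ of characteristic $0$. We begin with two rational curves on the surface (1.1). Put
$$\xi(r)=\frac{1+3r-9r^2-3r^3}{1+3r^2}$$
and
$$N=2s^3+6b^2s^2-3bs+b^3+1,\qquad L=3bs+b^3-1,\qquad K=s^2-b^2s+b.$$

**Proposition 2.1.** *Let $a,b\in k^*$, let $X$ be the surface $x^3+y^3+z^3=at^3$, and let $E=[1:-1:0:0]$. The formulas*
$$\Gamma(\lambda)=\frac{(T^3-1,\ -T^3+3T+1,\ 3T^2+3T)}{\lambda(T^2+T+1)},\qquad T=\frac{a\lambda^3}{9},$$
$$\Delta_b(\mu)=-\frac{a\mu^2}{2K}\,\bigl(\xi(r),\ \xi(-r),\ 2s\bigr),\qquad s=\frac{a\mu^3+1-b^3}{3b},\quad r=\frac{N}{3L},$$
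*define morphisms $\Gamma,\Delta_b:\mathbf P^1_k\to X$ with $\Gamma(0)=\Delta_b(\infty)=E$.*

*Proof.* The assertions on $\Gamma$ follow from Ryley's identity, in the form
$$(T^3-1)^3+(-T^3+3T+1)^3+(3T^2+3T)^3=9T(T^2+T+1)^3.$$

Put $e=1-9r^2$ and $o=3r-3r^3$, so that $e+o\sqrt{-3}=(1+r\sqrt{-3})^3$. Then $(e+o)^3+(e-o)^3=2e(e^2+3o^2)=2e(1+3r^2)^3$. This is a form of the classical formula for a $3$-isogeny, and it reads
$$\xi(r)^3+\xi(-r)^3=2-18r^2. \tag{2.1}$$
On the curve $v^2=1+4s^3$, expansion in powers of $b$ gives
$$N+Lv=(v+1)\Bigl(b+\frac{v-1}{2s}\Bigr)^3.$$
Taking norms to $k(s)$, we obtain
$$N^2-(1+4s^3)L^2=4K^3. \tag{2.2}$$
For $r=N/(3L)$, the identities (2.1) and (2.2) yield
$$\xi(r)^3+\xi(-r)^3+(2s)^3=-8K^3/L^2.$$
Our choice of $s$ makes $L=a\mu^3$, so $\Delta_b(\mu)$ satisfies (1.1). Its homogeneous coordinates $[\xi(r):\xi(-r):2s:-2K/(a\mu^2)]$ have degrees $6,6,3,4$ in $\mu$, and the first two have opposite leading coefficients. Hence $\Delta_b(\infty)=E$. ∎

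We return to an arbitrary smooth cubic surface $X$. If $A,B\in X$ are distinct and span a line not contained in $X$, let $A\circ B$ be the third point of intersection of this line with $X$. This defines a morphism on an open subset of $X\times X$.

Call the pair $(A,B)$ *transversal* if $A$, $B$ and $A\circ B$ are distinct. In that case $(A,A\circ B)$ is transversal and $A\circ(A\circ B)=B$. For any $P\in X$, projection from $P$ is separable of degree $2$. So the points $A$ for which $(A,P)$ is transversal form a dense open set, on which $\rho_P:A\mapsto A\circ P$ is an involution. If $P$ lies on no line of $X$, then $\rho_P$ extends to an automorphism of the blow-up of $X$ at $P$, the Geiser involution.

Suppose that $X(k)\neq\varnothing$. Then $X$ is $k$-unirational [Kol02]. Fix a dense open set $V\subset\mathbf A^2_k$ and a morphism $\varphi:V\to X$ that is finite étale onto a dense open subset of $X$. For $P\in X$ and $u=(u_1,\dots,u_4)\in V^4$, put
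$$P_0=P,\qquad P_i=\varphi(u_i)\circ P_{i-1},\qquad \Psi_P(u)=P_4.$$
Let $Z\subset X\times V^4$ be the open set on which the four pairs $(\varphi(u_i),P_{i-1})$ are transversal.

**Proposition 2.2.** *(a) The morphism $Z\to X\times X$, $(P,u)\mapsto(P,\Psi_P(u))$, is smooth, and all its geometric fibres are irreducible.*

*(b) For $P\in X(k)$, the rational map $\Psi_P:\mathbf A^8_k\dashrightarrow X$ is dominant, takes the value $P$ at some $k$-point, and contracts no divisor to a point.*

*Proof.* (a) We may assume $k$ algebraically closed. When $P,u_1,u_2,u_3$ are fixed, the map $u_4\mapsto P_4$ is étale. This gives smoothness.

Let $V_P\subset V^2$ be the open set on which the first two pairs are transversal, and let $\theta_P:V_P\to X$ be the smooth morphism $(u_1,u_2)\mapsto P_2$. Reversing the last two chords identifies the fibre of $Z$ over $(P,M)$ with $V_P\times_XV_M$. Each component of this fibre product dominates $X$. It therefore suffices to prove, for every $P$, that the fibre of $\theta_P$ over a general point $A\in X$ is irreducible.

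That fibre is the fibre product of the two étale maps $\rho_P\varphi$ and $\rho_A\varphi$, restricted to the transversal loci. We must show that the corresponding extensions of $k(X)$ are linearly disjoint.

Choose a curve $B\subset X$ outside which the extensions defined by $\varphi$ and by $\rho_P\varphi$ are unramified. Take $A$ outside $B$ and outside the lines of $X$, and let $Y$ be the blow-up of $X$ at $A$. On $Y$, our two extensions are unramified outside $B$ and outside $\rho_A(B)$ respectively.

These two curves have no common component when $A$ is general. Indeed, fix a point $C$ on each component of $B$; then $\rho_A(C)=\rho_C(A)\notin B$ for general $A$. The intersection of the two Galois closures is thus unramified in codimension $1$ on $Y$. By purity of the branch locus and the simple connectedness of $Y$, it equals $k(X)$. This proves (a).

(b) Dominance follows from (a), and $\Psi_P(v,v,v,v)=P$ for general $v\in V(k)$.

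For the last assertion, assume $k$ algebraically closed and write $\Psi_P(v,u_4)=\psi(v)\circ\varphi(u_4)$, where $\psi:\mathbf A^6\dashrightarrow X$ is dominant. Since $X$ is proper, both $\psi$ and $\varphi$ are defined in codimension $1$. Suppose that a prime divisor $H\subset\mathbf A^6\times\mathbf A^2$ is contracted to a point $M$.

If $H=H'\times\mathbf A^2$, take a general $v\in H'$. The map $u_4\mapsto\rho_{\psi(v)}\varphi(u_4)$ is dominant, a contradiction. The case $H=\mathbf A^6\times H'$ is symmetric.

In the remaining case, $H$ dominates both factors. For general $v$, the point $\psi(v)$ differs from $M$ and lies on no line of $X$, and $\varphi$ takes infinitely many values on the curve $H_v$. All these values lie on the line through $\psi(v)$ and $M$. This is impossible, as that line is not contained in $X$. ∎

**Proposition 2.3.** *Let $W\subset X\times X$ be the variety of pairs $(P,M)$ with $M\in T_P$ and $P\notin T_M$. The projection $W\to X$, $(P,M)\mapsto M$, is smooth, and all its geometric fibres are irreducible.*

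*Proof.* Assume $k$ algebraically closed. Choose coordinates in which $M=[1:0:0:0]$ and $X$ has equation $x_0^2g_1+x_0g_2+g_3=0$, where $g_i$ is a form of degree $i$ in $x_1,x_2,x_3$. The fibre over $M$ is defined in $X$ by $g_1\ne0$ and $2x_0g_1+g_2=0$. It is isomorphic to the part $g_1\neq0$ of the plane quartic
$$C:\quad g_2^2=4g_1g_3.$$
This part is smooth, because the double cover branched along it is an open subset of $X$. As $W$ is cut out by one equation in an open subset of $X\times X$, the projection is smooth.

The singular points of $C$ therefore lie on the line $g_1=0$. They are given by $g_1=g_2=g_3=0$ and correspond to the lines of $X$ through $M$. At such a point take local coordinates $u=g_1$ and $v$, and write $g_2=\alpha u+\beta v+\cdots$ and $g_3=\gamma u+\delta v+\cdots$. The quadratic part of $g_2^2-4g_1g_3$ has discriminant $16(\delta^2-\alpha\beta\delta+\beta^2\gamma)$. This is $16$ times the resultant of $x_0^2+\alpha x_0+\gamma$ and $\beta x_0+\delta$, which is nonzero because $X$ is smooth along the corresponding line. So $C$ has only ordinary nodes.

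If $C$ is reducible, it has at least three nodes, all on $g_1=0$. By Bézout's theorem this line is then a component. The residual cubic is smooth, since $C$ has no triple point. In all cases $C\setminus\{g_1=0\}$ is irreducible. ∎

## 3. Over the rationals

The aim of this section is to find a rational point whose tangent plane section has integral points everywhere locally. We first treat finitely many primes at a time.

**Proposition 3.1.** *Let $a$ be a nonzero integer with $a\not\equiv\pm4\pmod 9$, and let $\Sigma$ be a finite set of primes. Then (1.1) has a rational solution that is integral at every prime of $\Sigma$.*

*Proof.* Suppose that $\ell\ne3$, or that $\ell=3$ and $9\mid a$. Then $T=a/9$ lies in $\mathbf Z_\ell$, and one of $T^2\pm T+1$ is a unit. Indeed, both are odd if $\ell=2$, and for odd $\ell$ a common zero would satisfy $T\equiv0$. So one of $\Gamma(1)$, $\Gamma(-1)$ is $\ell$-integral. If $9\mid a$, weak approximation for $\lambda$ finishes the proof.

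Otherwise, after changing the sign of $a$, we may assume $a\equiv-1$, $-2$ or $-3\pmod 9$. We choose $b\in\mathbf Z$ and $\mu_3\in\mathbf Z_3^*$ as follows.

- If $a\equiv-1$, then $35/a\equiv1\pmod 9$ is a cube $\mu_3^3$. Take $b=3$. Then $s=1$, $N=75$, $L=35$ and $K=-5$.
- If $a\equiv-2$, take $b=-1$ and $\mu_3=1$. Then $s=-(a+2)/3\in3\mathbf Z$ and $N=2s^3+6s^2+3s\in9\mathbf Z$, while $L=a$ and $K=s^2-s-1$ are $3$-adic units.
- If $a\equiv-3$, take $b=1$ and $\mu_3=1$. Then $s=a/3=-1+3j$ with $j\in\mathbf Z$, and $N=9-27j+54j^3$, $L=3s$, $K=3-9j+9j^2$.

In each case $s$, $r=N/(3L)$ and $a/K$ lie in $\mathbf Z_3$. Hence $\Delta_b(\mu_3)$ is $3$-integral.

Let $A=(x,y,z)\in U$ satisfy $x+y\ne0$. The formula $F(x+\tau,y-\tau,z)=3(x+y)\tau(\tau+x-y)$ shows that $A\circ E$ is defined and equals $(y,x,z)$. The integral points found above satisfy $x+y\neq0$: this sum is a nonzero multiple of $T$ on $\Gamma$, and of $1-9r^2$ on $\Delta_b$.

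Consequently, the rational map
$$\mathbf P^1\times\mathbf P^1\dashrightarrow X,\qquad(\lambda,\mu)\mapsto\Gamma(\lambda)\circ\Delta_b(\mu),$$
is defined at $(0,\mu_3)$ and takes a $3$-integral value there. For $\ell\ne3$, it is defined and takes an $\ell$-integral value at one of $(\pm1,\infty)$. We conclude by weak approximation on $\mathbf P^1\times\mathbf P^1$. ∎

Now let $F$ be arbitrary. For an open set $\Omega\subset U(\mathbf Q_\ell)$, let $\Omega^\sharp$ be the set of $P\in U(\mathbf Q_\ell)$ such that some $\mathbf Q_\ell$-line cuts out a cycle $2P+R$ on $X$ with $R\in\Omega$. We allow $R=P$. By (1.2), the set $\Omega^\sharp$ is open.

**Lemma 3.2.** *(a) If no line of $\mathbf P^2(\mathbf F_\ell)$ consists entirely of zeros of $f$, then $\mathcal U(\mathbf Z_\ell)\subset\mathcal U(\mathbf Z_\ell)^\sharp$.*

*(b) If $F=x^3+y^3+z^3-a$, this inclusion holds for every $\ell$.*

*(c) Suppose that $\ell\geq5$ and that the curve $f=0$ is smooth modulo $\ell$. Then $\mathcal U(\mathbf Z_\ell)^\sharp$ contains every $P\in U(\mathbf Q_\ell)$ whose reduction in $\mathbf P^3(\mathbf F_\ell)$ is not a flex of the curve $t=f=0$.*

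*Proof.* (a) Let $P\in\mathcal U(\mathbf Z_\ell)$. The kernel $\Lambda\subset\mathbf Z_\ell^3$ of $dF_P$ is a direct summand of rank $2$. By hypothesis it contains a vector $w$ with $f(w)\in\mathbf Z_\ell^*$. Then $R(P,w)$ is integral.

(b) For $\ell\ge5$, part (a) applies. For $\ell\in\{2,3\}$ we have $f(w)\equiv w_1+w_2+w_3\pmod\ell$. So the same argument works unless $\Lambda$ reduces to the plane $w_1+w_2+w_3=0$. In that case the coordinates of $P=(x,y,z)$ have equal valuations. Recall that $q_P(w)=3(xw_1^2+yw_2^2+zw_3^2)$.

If $\ell=3$, choose $w\in\Lambda$ congruent to $(1,1,1)$ modulo $3$. Then $f(w)\equiv3\pmod 9$ and $3\mid q_P(w)$.

If $\ell=2$, choose $w=(1,1,-(x^2+y^2)/z^2)$. Then $w_3\equiv-2\pmod 8$, so $f(w)\equiv2\pmod 8$ and $2\mid q_P(w)$.

In both cases $R(P,w)$ is integral.

(c) If $P$ is integral, part (a) applies. Otherwise $P$ reduces to a point of the curve $t=f=0$. This curve is smooth, so the reduction of $X$ is smooth at that point, with tangent plane different from $t=0$.

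Represent $P$ by a primitive vector of $\mathbf Z_\ell^4$, and write the kernel of $dG_P$ as $\mathbf Z_\ell P\oplus\Lambda$. For $v\in\Lambda$ we have $G(\tau P+v)=\tau g(v)+G(v)$, where $g$ is an integral quadratic form on $\Lambda$. The form $g$ is nonzero modulo $\ell$, since $P$ does not reduce to a flex. The linear form $t$ on $\Lambda$ is also nonzero modulo $\ell$. We can thus choose $v$ such that $g(v)t(v)$ is a unit. The residual point $g(v)v-G(v)P$ then has a unit as its $t$-coordinate, so it is integral. ∎

Call a *box* any family $(\Omega_\ell)_\ell$ of nonempty open sets $\Omega_\ell\subset U(\mathbf Q_\ell)$ with $\Omega_\ell=\mathcal U(\mathbf Z_\ell)$ for almost all $\ell$.

**Proposition 3.3.** *Assume $X(\mathbf Q)\ne\varnothing$. There is a finite set of primes $S$, depending only on $F$, with the following property. Let $(\Omega_\ell)$ be a box, and suppose that some point of $U(\mathbf Q)$ lies in $\Omega_\ell^\sharp$ for all $\ell\in S$. Then there exists $P\in U(\mathbf Q)$ such that:*

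1. *$P\in\Omega_\ell^\sharp$ for every prime $\ell$;*
2. *on the plane $\ker dF_P$, the form $f$ is irreducible over $\mathbf Q$ and the form $q_P$ is nonzero.*

*Proof.* We use a standard fact. A smooth morphism of $\mathbf Q$-varieties with proper target and irreducible geometric fibres is surjective on $\mathbf Q_\ell$-points for almost all $\ell$. This follows by spreading out, the Lang–Weil estimates and Hensel's lemma.

Let $S$ consist of $2$, $3$, the primes of bad reduction of $f=0$, and the primes at which this surjectivity fails for $Z\to X\times X$ or for $W\to X$. It is finite by Propositions 2.2 and 2.3.

For $\ell\notin S$, the set $\Omega_\ell^\sharp$ is nonempty. Indeed, the pairs $(P,M)\in W(\mathbf Q_\ell)$ with $M\in\Omega_\ell$ form a nonempty open set. The variety $W$ is smooth and irreducible, and $P\in D$ defines a proper closed subset of it. So one of these pairs has $P\in U$, and then $P\in\Omega_\ell^\sharp$.

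Let $A$ be the rational point in the hypothesis, and put $\Psi=\Psi_A$. Let $\Phi\subset D$ be the finite scheme of flexes, cut out by the Hessian of $f$. Let $O\subset\mathbf A^8$ be the largest open set on which $\Psi$ is defined and avoids $\Phi$. By Proposition 2.2 (b), its complement has codimension at least $2$.

For every $\ell$, the open set
$$O_\ell=\{u\in O(\mathbf Q_\ell):\Psi(u)\in\Omega_\ell^\sharp\}$$
is nonempty. For $\ell\in S$, this holds because $\Psi$ takes the value $A$. For $\ell\notin S$, it holds because $\Psi$ takes every value in $X(\mathbf Q_\ell)$.

Spread out $\Psi:O\to X\setminus\Phi$ to a model $\mathcal O$ of $O$. By Lemma 3.2 (c), there is a finite set $\Sigma\supset S$ such that, for $\ell\notin\Sigma$,
$$\Omega_\ell=\mathcal U(\mathbf Z_\ell)\qquad\text{and}\qquad\varnothing\ne\mathcal O(\mathbf Z_\ell)\subset O_\ell.$$

We now turn condition 2 into a local condition. Over the function field $\mathbf Q(u)$, the restriction of $f$ to $\ker dF_{\Psi(u)}$ is irreducible. A zero would give a rational map $\mathbf A^8\dashrightarrow D$, necessarily constant since $D$ has genus $1$. Its value would lie on all tangent planes of $X$, whereas a general line through a point of $X$ is transversal.

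By Hilbert's irreducibility theorem, there is $u'\in O(\mathbf Q)$ such that $\Psi(u')$ lies in $U$ and satisfies condition 2. Here we use that $q_P$ vanishes on $\ker dF_P$ only at the finitely many Eckardt points. By Chebotarev's theorem, we can choose $\ell_1\notin\Sigma$ such that $u'\in\mathcal O(\mathbf Z_{\ell_1})$ and such that the binary cubic form attached to $\Psi(u')$ remains irreducible over $\mathbf Q_{\ell_1}$. Shrink $O_{\ell_1}$ to a neighbourhood of $u'$ on which condition 2 holds over $\mathbf Q_{\ell_1}$.

The complement of a closed subset of codimension at least $2$ in affine space satisfies strong approximation away from the real place [CX18, Prop. 3.6]. So there is $u\in O(\mathbf Q)$ lying in $O_\ell$ for $\ell\in\Sigma\cup\{\ell_1\}$ and in $\mathcal O(\mathbf Z_\ell)$ for all other $\ell$. The point $P=\Psi(u)$ has the required properties. ∎

## 4. Over the integers

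We can now prove the main results.

**Theorem 4.1.** *Let $a$ be a nonzero integer with $a\not\equiv\pm4\pmod 9$. There are infinitely many primes $p$ for which*
$$x^3+y^3+z^3=ap^3$$
*has a solution in integers $x,y,z$ not all divisible by $p$.*

*Moreover, there is an integer $m_a\geq1$ with the following property. For any $m\ge 1$ prime to $m_a$ and any solution $(x_0,y_0,z_0)$ of (1.1) modulo $m$, one may require in addition that $(x,y,z)\equiv p\,(x_0,y_0,z_0)\pmod m$.*

The hypothesis on $a$ is necessary, since $p^3\equiv\pm1\pmod 9$ for $p\ne3$.

Say that $M\in U(\mathbf Q)$ has a *simple pole* at $p$ if $pM$ is $p$-integral and $M$ is not.

**Theorem 4.2.** *Assume $X(\mathbf Q)\ne\varnothing$, and let $S$ be as in Proposition 3.3. Let $(\Omega_\ell)$ be a box such that some point of $U(\mathbf Q)$ lies in $\Omega_\ell^\sharp$ for all $\ell\in S$. Then, for infinitely many primes $p$, there is a point of $U(\mathbf Q)$ that has a simple pole at $p$ and lies in $\Omega_\ell$ for every $\ell\ne p$.*

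The analytic input is the following.

**Theorem** (Heath-Brown and Moroz [HBM04]). *Let $g\in\mathbf Z[m,n]$ be a binary cubic form, irreducible over $\mathbf Q$. Let $m_0,n_0\in\mathbf Z$, and let $c,d$ be positive integers. Suppose that the polynomial $g(m_0+dm,n_0+dn)/c$ has integer coefficients and that no prime divides all its values on $\mathbf Z^2$. Then these values include infinitely many primes.*

*Proof of Theorem 4.2.* Let $P$ be given by Proposition 3.3, and let $e_1,e_2$ be a basis of $\mathbf Z^3\cap\ker dF_P$. Put
$$g(m,n)=f(me_1+ne_2),\qquad h(m,n)=q_P(me_1+ne_2),$$
$$R(m,n)=P-\frac{h(m,n)}{g(m,n)}\,(me_1+ne_2).$$
The cubic form $g$ is irreducible and the quadratic form $h$ is nonzero, so their resultant is nonzero.

Choose a finite set of primes $\Sigma\supset\{2,3\}$ such that, for $\ell\notin\Sigma$, we have $\Omega_\ell=\mathcal U(\mathbf Z_\ell)$, the point $P$ and the form $h$ are $\ell$-integral, and the resultant of $g$ and $h$ is an $\ell$-adic unit.

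Let $\ell\in\Sigma$. Since $P\in\Omega_\ell^\sharp$ and $R$ is homogeneous of degree $0$, the conditions $g(m,n)\ne0$ and $R(m,n)\in\Omega_\ell$ define a nonempty open subset of $\mathbf Z_\ell^2$. Choose $(m_0,n_0)\in\mathbf Z^2$ in all these subsets. Let $c$ be the largest divisor of $g(m_0,n_0)$ composed of primes of $\Sigma$. Let $d$ be a power of $\prod_{\ell\in\Sigma}\ell$ so large that, for each $\ell\in\Sigma$, we have $c\ell\mid d$ and $R$ maps the class $(m_0,n_0)+d\mathbf Z^2$ into $\Omega_\ell$.

The polynomial $g(m_0+dm,n_0+dn)/c$ has integer coefficients, and its values are prime to every $\ell\in\Sigma$. If $\ell\notin\Sigma$, then $\ell\nmid d$, $\ell\geq5$, and $g$ is nonzero modulo $\ell$. So $\ell$ does not divide all the values. By the theorem of Heath-Brown and Moroz, for infinitely many primes $p\notin\Sigma$ there is a pair $(m,n)\equiv(m_0,n_0)\pmod d$ with
$$g(m,n)=cp.$$

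The point $R(m,n)$ lies in $\Omega_\ell$ for $\ell\in\Sigma$, and it is integral at every prime outside $\Sigma\cup\{p\}$. As $p^2\nmid g(m,n)$, the pair $(m,n)$ is nonzero modulo $p$, and so is $me_1+ne_2$. As $p$ does not divide the resultant, $h(m,n)$ is a $p$-adic unit. Hence $R(m,n)$ has a simple pole at $p$. ∎

*Proof of Theorem 4.1.* The surface $X$ contains the rational point $E$. Put $m_a=3|a|\prod_{\ell\in S}\ell$, and let $\Omega_\ell$ be the set of points of $\mathcal U(\mathbf Z_\ell)$ congruent to $(x_0,y_0,z_0)$ modulo $m\mathbf Z_\ell$. This set is nonempty, by Hensel's lemma if $\ell\mid m$ and by Proposition 3.1 otherwise.

Proposition 3.1 also gives a rational point that is integral at every $\ell\in S$. By Lemma 3.2 (b), this point lies in $\mathcal U(\mathbf Z_\ell)^\sharp=\Omega_\ell^\sharp$ for these $\ell$. Theorem 4.2 now provides points $M$ with a simple pole at $p\nmid m$, for infinitely many $p$, and we take $(x,y,z)=pM$. ∎

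For other surfaces, Theorem 4.2 has the following consequences.

**Corollary 4.3.** *(a) Assume $X(\mathbf Q)\ne\varnothing$. For every box $(\Omega_\ell)$ and infinitely many primes $p$, there is a point of $U(\mathbf Q)$ that has a simple pole at $p$ and lies in $\Omega_\ell$ for all $\ell\notin S\cup\{p\}$.*

*(b) Assume that $f$ satisfies the hypothesis of Lemma 3.2 (a) at every prime, and that $X(\mathbf Q)$ is dense in the Brauer–Manin set of $X$. If there is no integral Brauer–Manin obstruction for $F=0$, then this equation has a rational solution with denominator $p$ for infinitely many primes $p$.*

*Proof.* (a) Replace $\Omega_\ell$ by $U(\mathbf Q_\ell)$ for $\ell\in S$. Since $D$ contains no line, we have $U(\mathbf Q_\ell)^\sharp=U(\mathbf Q_\ell)$. Also $U(\mathbf Q)\neq\varnothing$, by unirationality. So Theorem 4.2 applies.

(b) An integral adelic point orthogonal to $\operatorname{Br}(U)$ is orthogonal to $\operatorname{Br}(X)$. Thus $X(\mathbf Q)\ne\varnothing$, and some rational point is integral at every prime of $S$. Apply Lemma 3.2 (a) and Theorem 4.2. ∎

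The density hypothesis in (b) is conjectured by Colliot-Thélène and Sansuc for all smooth cubic surfaces. It holds when $X$ contains a rational line: contract the line and apply the theorem of Salberger and Skorobogatov [SS91] on quartic del Pezzo surfaces with a rational point.

## 5. Remarks, an example and questions

### 5.1. The Brauer–Manin obstruction

**Remark 5.1.** For the surface (1.1) one has $\operatorname{Br}(U)=\operatorname{Br}(X)$ by [CTW12, Prop. 3.1]. This group is finite modulo constants, so for large $p$ each of its elements is constant on $X(\mathbf Q_p)$. Take a solution with denominator $p$, and replace its $p$-adic component by any point of $\mathcal U(\mathbf Z_p)$. The result is an integral adelic point orthogonal to $\operatorname{Br}(U)$. In this way Theorem 4.1 recovers [CTW12, Th. 4.1 (a)], with an adelic point whose components at all places but one come from a single rational point.

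### 5.2. A counterexample to density

Question 5.8 (ii) of [CTW12] asks, over $\mathbf Q$, whether $U(\mathbf Q)$ is dense in the subset of $U(\mathbf A^f_{\mathbf Q})\times\pi_0(U(\mathbf R))$ orthogonal to $\operatorname{Br}(U)$. Although the degree is odd, an archimedean phenomenon can intervene. It is of the kind studied on other log K3 surfaces in [Har17] and [JS17]. The Brauer class used below appears in [CTWX20] and [LM21].

**Example 5.2.** Let $X$ be the smooth cubic surface $t(x^2+y^2+z^2)-xyz=2t^3$. In this example, $D$ will be a hyperplane section other than $t=0$. In the chart $t=1$ we have
$$(2z-xy)^2+8=(x^2-4)(y^2-4).$$
By symmetry, the quaternion classes $(x^2-4,-2)$, $(y^2-4,-2)$ and $(z^2-4,-2)$ are equal. Call this class $\alpha$. The function $x^2-4$ has odd valuation only along the curves $x=\pm2$, $(y\mp z)^2=-2$, on which $-2$ is a square. Hence $\alpha\in\operatorname{Br}(X)$.

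The set $C\subset X(\mathbf R)$ on which $\alpha$ is nontrivial is open and closed. The three expressions for $\alpha$ show that it is contained in the cube $[-2,2]^3$. It contains the rational point $P=(1,1,1)$. By Bertini's theorem, some rational plane close to $t=0$ misses this cube and cuts out a smooth curve $D$. Put $U=X\setminus D$, so that $C$ is a compact subset of $U(\mathbf R)$.

The group $\operatorname{Br}(U)/\operatorname{Br}(\mathbf Q)$ is finite [CTW12, §5.1]. So $P$ has a compact open neighbourhood $\Omega\subset U(\mathbf A^f_{\mathbf Q})$ on which every element of $\operatorname{Br}(U)$ has constant local invariants. The product of $\Omega$ with the real component of $P$ is then orthogonal to $\operatorname{Br}(U)$.

By the reciprocity law applied to $\alpha$, every rational point in $\Omega$ lies in $C$. Since $\Omega\times C$ is compact and $U$ is affine, there are only finitely many such points. As $\Omega$ is infinite, the question has a negative answer for $U$.

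Choose a congruence class inside $\Omega$ that avoids these finitely many points, and make the corresponding affine change of variables. This even gives an integral model of $U$ with no integral point and no integral Brauer–Manin obstruction.

### 5.3. What remains

Each curve used in Section 4 has three points at infinity. By Siegel's theorem it carries only finitely many $\mathbf Z[1/p]$-points for a given $p$. The method therefore gives no way to prescribe $p$, or to remove it. We have also not treated the second equation of [CTW12], for which we lack an analogue of Proposition 3.1.

**Questions 5.3.** (i) Is there a finite set of primes $\Sigma$ such that every integer is a sum of three cubes of $\Sigma$-integers?

(ii) For every nonzero integer $a$, does $x^3+y^3+2z^3=a$ have a rational solution with denominator $p$ for infinitely many primes $p$?

## References

[AP26] *Arithmetic purity of strong approximation for certain del Pezzo varieties*, preprint, arXiv:2612.19883.

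[BS21] A. R. Booker and A. V. Sutherland, On a question of Mordell, *Proc. Natl. Acad. Sci. USA* **118** (2021).

[CTW12] J.-L. Colliot-Thélène and O. Wittenberg, Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines, *Amer. J. Math.* **134** (2012), 1303–1327; arXiv:0911.3539.

[CTWX20] J.-L. Colliot-Thélène, D. Wei and F. Xu, Brauer–Manin obstruction for Markoff surfaces, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* **21** (2020).

[CX18] Y. Cao and F. Xu, Strong approximation with Brauer–Manin obstruction for toric varieties, *Ann. Inst. Fourier* **68** (2018), 1879–1908.

[Gre26] B. Grechuk, Cubic Diophantine equations: integer solutions beyond direct search, arXiv:2612.06358.

[Har17] Y. Harpaz, Geometry and arithmetic of certain log K3 surfaces, *Ann. Inst. Fourier* **67** (2017).

[HB92] D. R. Heath-Brown, The density of zeros of forms for which weak approximation fails, *Math. Comp.* **59** (1992), 613–623.

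[HB01] D. R. Heath-Brown, Primes represented by $x^3+2y^3$, *Acta Math.* **186** (2001), 1–84.

[HBM04] D. R. Heath-Brown and B. Z. Moroz, On the representation of primes by cubic polynomials in two variables, *Proc. London Math. Soc.* **88** (2004), 289–312.

[HW16] Y. Harpaz and O. Wittenberg, On the fibration method for zero-cycles and rational points, *Ann. of Math.* **183** (2016), 229–295.

[JS17] J. Jahnel and D. Schindler, On integral points on degree four del Pezzo surfaces, *Israel J. Math.* **222** (2017); arXiv:1602.03118.

[Kol02] J. Kollár, Unirationality of cubic hypersurfaces, *J. Inst. Math. Jussieu* **1** (2002), 467–476.

[LM21] D. Loughran and V. Mitankin, Integral Hasse principle and strong approximation for Markoff surfaces, *Int. Math. Res. Not.* (2021), 14086–14122.

[LMU23] J. Lyczak, V. Mitankin and H. Uppal, Cubic surfaces failing the integral Hasse principle, arXiv:2311.10008.

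[Man86] Yu. I. Manin, *Cubic forms*, second edition, North-Holland, 1986.

[Ryl25] S. Ryley, *The Ladies' Diary* (1825), p. 35.

[SD01] P. Swinnerton-Dyer, Weak approximation and $R$-equivalence on cubic surfaces, in *Rational points on algebraic varieties*, Progr. Math. **199**, Birkhäuser, 2001, 357–404.

[SS91] P. Salberger and A. N. Skorobogatov, Weak approximation for surfaces defined by two quadratic forms, *Duke Math. J.* **63** (1991), 517–536.

[SW19] E. Sofos and Y. Wang, Finite saturation for unirational varieties, *Int. Math. Res. Not.* (2019).

[Wan21] V. Y. Wang, Sums of cubes and the Ratios Conjectures, arXiv:2108.03398.

[Woo15] T. D. Wooley, Sums of three cubes, II, *Acta Arith.* **170** (2015), 73–100.
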